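\documentclass{article}

\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[numbers]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\tr}{tr}

\title{Polynomial Borel dimension growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many constructions in Borel combinatorics start from a colouring with few colours whose monochromatic pieces are bounded and far apart.
Property A, a form of amenability, supplies such colourings, but the direct argument does not control the number of colours.
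Greb\'ik, Marks, Rozho\v{n} and Shinko conjectured that, for Borel graphs of bounded degree, this number can be made subexponential in the required separation $r$.
We prove the conjecture with the polynomial bound $O(r^5)$.
More generally, a Borel graph of maximum degree $\Delta$ with Borel property A has a Borel colouring with $O(\log^5\Delta)$ colours and monochromatic components of bounded size.
The proof repeatedly halves a fractional colouring, using a Borel substitute for a Gaussian sample shared by all vertices.
It follows that Borel dimension growth is either polynomially bounded or exponential, and that it is polynomially bounded for every Borel action of a finitely generated amenable group.
For graphs with Borel property A we also obtain a Borel local lemma under a quasi-polynomial condition, and show that the Borel and ordinary chromatic numbers differ by a factor of at most $O(\log^5\Delta)$.
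\end{abstract}

\section{Introduction}

Decomposing a space into bounded pieces is a basic step in coarse geometry and in Borel combinatorics \citep{gromov,cjmst-dim,bw}.
One colours the points so that each colour class consists of bounded pieces at mutual distance greater than $r$, and then works on the pieces one colour at a time.
If the number of colours can be bounded independently of $r$, the space has finite asymptotic dimension.
Many amenable groups, including $\Z\wr\Z$, fail this condition.

For such spaces one studies the \emph{dimension growth}, the number of colours as a function of $r$.
In a graph of bounded degree it is at most exponential.
Dranishnikov \citep{dran} showed that polynomial dimension growth implies Yu's property A \citep{yu}, and Ozawa \citep{ozawa} extended this to subexponential growth.
Dranishnikov and Sapir \citep[Question 2.13]{ds} asked about the converse.
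Greb\'ik, Marks, Rozho\v{n} and Shinko \citep[Conjecture 7.3]{gmrs} conjectured that the converse holds even with Borel colourings: a bounded-degree Borel graph with Borel property A should have subexponential Borel dimension growth.

We prove this conjecture, and show that $O(r^5)$ colours suffice.
Property A gives a long list of admissible colour classes such that each vertex lies in most of them.
A random sublist covers any given vertex with high probability, but may leave some vertices uncovered.
The local lemma does not apply to this choice, because all vertices depend on the same random variables.
We therefore let the choice vary in space.
Each vertex holds its own version of a common Gaussian sample, which must look typical to that vertex and must be close, in most coordinates, to the versions held by all its neighbours.
A second-variation argument shows that such versions can be built up gradually on any finite set, at a controlled cost on its boundary.
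A second use of property A makes the total boundary cost small at every vertex.

Section~\ref{sec:background} fixes the definitions.
Section~\ref{sec:halving} presents the construction and the main theorem, Section~\ref{sec:results} derives the conjecture and further consequences, and Section~\ref{sec:discussion} lists what remains open.
The longer proofs are in Appendix~\ref{app:proofs}.

\section{Background}\label{sec:background}

\subsection{Borel graphs}

Throughout, $X$ is a standard Borel space with a fixed Borel linear order, and $\rho:X^2\to[0,\infty]$ is a Borel extended metric of \emph{bounded geometry}: for each finite $R$, the balls of radius $R$ have uniformly bounded cardinality.
The main example is the path metric of a Borel graph of bounded degree.
A Borel graph $H$ on $X$ is \emph{controlled} if its edges have bounded $\rho$-length.
We write $u\sim v$ for adjacency in $H$, and $H^r$ for the graph joining distinct vertices at $H$-distance at most $r$.

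We use two standard facts.
Quantifying over a ball preserves Borelness, by the Lusin--Novikov theorem.
A Borel graph of maximum degree $d$ has a Borel proper colouring with $d+1$ colours \citep[Proposition 4.6]{kst}.

\subsection{Dimension growth}

Call a Borel set $U\subseteq X$ \emph{$H$-clustered} if the components of the induced graph $H[U]$ have uniformly bounded finite size.
For a Borel graph $G$ of bounded degree and an integer $r\geq1$, let
\[
 d_G(r)=\min\{n: X\text{ is a union of $n$ sets that are $G^r$-clustered}\}.
\]
This function is the \emph{Borel dimension growth} of $G$; it is customary to subtract one, which does not affect our statements.
For countable $X$ it is the dimension growth of \citep{ds}.
A ball of radius $r/2$ meets at most one $G^r$-component of each set.
Hence upper bounds on $d_G$ also apply to the variant of dimension growth defined through multiplicities of covers.

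\subsection{Property A and fractional colourings}

The space $(X,\rho)$ has \emph{Borel property A} if, for all $R,\varepsilon>0$, there are $R'<\infty$ and probability measures $\mu_v$ supported on the balls $B(v,R')$ such that $(v,w)\mapsto\mu_v(w)$ is Borel and
\[
 \|\mu_u-\mu_v\|_1\leq\varepsilon\qquad\text{whenever }\rho(u,v)\leq R.
\]
The F\o lner form of the property, used in \citep{gmrs}, gives such measures by normalising indicator functions.
A graph has Borel property A if its path metric does.

An \emph{$(N,\eta)$-system} for $H$ is a list $U_1,\dots,U_N$ of $H$-clustered sets such that each vertex is missing from at most $\eta N$ of them.
If $\eta<1$, the sets cover $X$.
Min-wise hashing \citep{broder} turns property A into such systems.

\begin{lemma}\label{lem:system}
Suppose that $(X,\rho)$ has Borel property A and $H$ is controlled. For every $\eta>0$ and all sufficiently large $M$, there is an $(M,\eta)$-system for $H$.
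\end{lemma}

The proof is in Appendix~\ref{app:system}.
The length $M$ that it gives depends on the support radius $R'$, which may be arbitrarily large.
Our task is to replace it by a length depending only on the degree of $H$.

\section{Gaussian halving}\label{sec:halving}

In this section $(X,\rho)$ has Borel property A and $H$ is a controlled graph of maximum degree at most $\Delta$, where $\Delta\geq2$.
Put $\ell=\log(2\Delta+1)$ and let $Z$ be a standard normal variable.

To halve a system, we arrange its sets in pairs $(U_t^+,U_t^-)$ and let a number $x_t(v)$ decide which member of pair $t$ is used at $v$.
The decisions must be nearly fair to every vertex, and most of them must be constant on its neighbourhood.
The following theorem provides such numbers.

\begin{theorem}\label{thm:sample}
There is an absolute constant $C_0$ with the following property.
Let $0<\delta\leq1/4$ and $N\geq C_0\ell^5\delta^{-20}$.
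For $v\in X$ and $t\in[N]$, let $h_{v,t}:\R\to[0,1]$ be smooth and $2\pi$-periodic, with $|h_{v,t}'|\leq\delta^{-1}$ and $|h_{v,t}''|\leq\delta^{-2}$.
Suppose that $v\mapsto(h_{v,t})_t$ is Borel and takes finitely many values.
Then there is a Borel map $x:X\to\R^N$ such that, for every $v\in X$,
\begin{equation}\label{eq:sample}
 \frac1N\sum_{t=1}^N\Bigl(h_{v,t}(x_t(v))+\one\bigl\{\exists\,u\sim v:\ |x_t(u)-x_t(v)|>3\delta\bigr\}\Bigr)
 \leq\frac1N\sum_{t=1}^N\E h_{v,t}(Z)+4\delta.
\end{equation}
\end{theorem}

We construct $x$ by following the backward heat flow.
Set $p=\ell/\delta^2$ and
\[
 g_{v,t}(s,y)=\delta\,\E h_{v,t}\bigl(y+\sqrt{1-s}\,Z\bigr),\qquad 0\leq s\leq1.
\]
With primes denoting derivatives in $y$,
\begin{equation}\label{eq:heat}
 0\leq g_{v,t}\leq\delta,\qquad |g_{v,t}'|\leq1,\qquad |g_{v,t}''|\leq p,\qquad \partial_sg_{v,t}=-\tfrac12g_{v,t}''.
\end{equation}
An \emph{arc} is an ordered pair $(v,u)$ of adjacent vertices, with tail $v$ and head $u$.
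A \emph{state} consists of a vector $x(v)\in\R^N$ for each vertex and a real number $z_{vu}$ for each arc.
Define
\begin{align*}
 O_{v,t}&=\frac1p\log\Bigl(1+\sum_{u\sim v}\sum_{\pm}\exp\bigl(p\,[z_{vu}\pm(x_t(u)-x_t(v))]\bigr)\Bigr),\\
 P_v&=\frac1p\log\Bigl(1+\sum_{u\sim v}\exp(-pz_{uv})\Bigr),\\
 F_v(s;x,z)&=\frac1N\sum_{t=1}^N\bigl(g_{v,t}(s,x_t(v))+O_{v,t}\bigr)+P_v.
\end{align*}
The term $O_{v,t}$ is a smoothed oscillation of coordinate $t$ around $v$.
Increasing $z_{vu}$ raises $F_v$ and lowers $F_u$, so the variables $z$ let neighbours pass small errors to each other.
The term $P_v$ limits these transfers.

We start at time $s=0$ with the zero state, and aim to reach time $1$ with little increase in any $F_v$.
Each vertex has its own time $s_v$, and we work on one finite set at a time.
For finite $A\subseteq X$, let $\partial A$ be the set of vertices outside $A$ with a neighbour in $A$, and let $A^+=A\cup\partial A$.
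The \emph{$A$-movable} variables are the $x(v)$ with $v\in A$ and the $z_e$ for arcs $e$ with an endpoint in $A$.
They occur only in the functions $F_v$ with $v\in A^+$.

\begin{algorithm}[ht]
\caption{Construction of the shared sample}\label{alg:sample}
\begin{algorithmic}[1]
\STATE {\bfseries Input:} functions $h_{v,t}$ and an $(M,q)$-system $A_1,\dots,A_M$ for $H^2$.
\STATE Set $x\gets0$, $z\gets0$, and $s_v\gets0$ for all $v$.
\FOR{$j=1$ {\bfseries to} $M$}
 \STATE On each component $A$ of $H^2[A_j]$, apply Lemma~\ref{lem:advance} with $\tau=1/M$.
 \STATE Set $s_v\gets s_v+1/M$ for all $v\in A_j$.
\ENDFOR
\STATE {\bfseries Return:} $x$.
\end{algorithmic}
\end{algorithm}

\subsection{Validity of Algorithm~\ref{alg:sample}}

The two lemmas below use the hypotheses on $\delta$, $N$ and $h_{v,t}$ from Theorem~\ref{thm:sample}.
They concern finite sets and do not use property A.

\subsubsection{Stability at a constrained minimum}

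Given a state and times $s_v$, write
\[
 \bar g_v=\frac1N\sum_{t=1}^Ng_{v,t}''(s_v,x_t(v)).
\]
Advancing time changes $F_v$ at rate $-\bar g_v/2$.
Our main estimate bounds this rate on average at a constrained minimum, with the Lagrange multipliers as weights.

\begin{lemma}\label{lem:stable}
There is a number $L=L(\Delta,\delta)>0$ such that the following holds.
Let $A$ be finite, let $\alpha_v\geq0$ and $s_v\in[0,1]$ for $v\in A^+$, and put $\Lambda=\sum_{v\in A^+}\alpha_vF_v(s_v;\cdot)$.
Suppose that at a given state:
\begin{enumerate}
\item[(i)] $\partial\Lambda/\partial z_e=0$ for every $A$-movable $z_e$;
\item[(ii)] the second derivative of $\Lambda$ is nonnegative in every $A$-movable direction in which all the functions $F_v(s_v;\cdot)$, $v\in A^+$, have first derivative zero.
\end{enumerate}
Then
\[
 \sum_{v\in A}\alpha_v\bar g_v\geq-\delta^2\sum_{v\in A}\alpha_v-L\sum_{v\in\partial A}\alpha_v.
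\]
\end{lemma}

The proof, in Appendix~\ref{app:stable}, is a dimension count.
Condition (i) defines a weighted graph.
Suppose that its Laplacian, on a suitably chosen subset, has $k$ small eigenvalues.
Perturbing each coordinate $x_t$ by the corresponding eigenfunctions gives $Nk$ directions that cost little oscillation.
The variables $z$ cheaply cancel the first-order changes in the $F_v$, except in $k$ directions.
When $N$ is large, imposing these $k$ remaining conditions has little effect on the trace of the Hessian.

\subsubsection{Advancing time on a finite set}

A continuity argument converts the weighted inequality into a bound at every vertex.

\begin{lemma}\label{lem:advance}
Let $A$ be finite, let $(x,z)$ be any state, and let $s_v\in[0,1]$ for $v\in A^+$.
Let $\tau\geq0$ satisfy $s_v+\tau\leq1$ for $v\in A$.
There is a state $(x',z')$, differing from $(x,z)$ only in the $A$-movable variables, such that
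\begin{align*}
 F_v(s_v+\tau;x',z')&\leq F_v(s_v;x,z)+\delta^2\tau&&(v\in A),\\
 F_v(s_v;x',z')&\leq F_v(s_v;x,z)+L\tau&&(v\in\partial A).
\end{align*}
\end{lemma}

The boundary cost is linear in $\tau$, and $L$ does not depend on the size of $A$.
In Algorithm~\ref{alg:sample}, a vertex is on a boundary in at most $qM$ rounds, so its total boundary cost is at most $Lq$.
Lemma~\ref{lem:system} lets us choose $q$ after $L$.
Appendices~\ref{app:advance} and~\ref{app:sample} prove Lemma~\ref{lem:advance} and Theorem~\ref{thm:sample}.

\subsection{Colourings with few colours}

Applying Theorem~\ref{thm:sample} to smoothed indicators gives the halving step.

\begin{lemma}\label{lem:halve}
Let $0<\delta\leq1/4$ and $N\geq C_0\ell^5\delta^{-20}$.
If $H$ has a $(2N,\eta)$-system, then it has an $(N,\eta+13\delta)$-system.
\end{lemma}

The losses in successive halvings form a geometric series dominated by its last term.
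The initial length therefore does not affect the outcome.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds.
Let $(X,\rho)$ have bounded geometry and Borel property A, and let $H$ be a controlled Borel graph of maximum degree at most $\Delta$, where $\Delta\geq2$.
For every $\eta\in(0,1)$, the graph $H$ has an $(N,\eta)$-system with $N\leq C\eta^{-20}\log^5\Delta$.
In particular, $H$ has a Borel colouring with $O(\log^5\Delta)$ colours whose monochromatic components have uniformly bounded size.
\end{theorem}

Both statements are proved in Appendix~\ref{app:main}.

\subsection{Position in the literature}

The implication from slow dimension growth to property A is due to \citep{dran,ozawa}.
In the other direction, polynomial or subexponential bounds were known for particular classes, such as solvable subgroups of Thompson's group \citep{ds} and certain coarse median spaces \citep{anwz}.
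In the Borel setting, finite asymptotic dimension was developed in \citep{cjmst-dim} and dimension growth in \citep{gmrs}.
Theorem~\ref{thm:main} needs no algebraic structure and no bound on the support radii in property A.

Several ingredients of the proof have established precedents.
Repeated halving is a standard use of discrepancy \citep{lsv}.
Moving in the kernel of the tight constraints goes back to Beck and Fiala \citep{bf}, and underlies the Gaussian walk of Lovett and Meka \citep{lm}.
Taking the trace of a second variation over a family of deformations is familiar from the work of Lawson and Simons \citep{ls}.
We also use the level-set integration from the proof of Cheeger's inequality.
The additional elements here are the transfer variables $z$, the count of small eigenvalues, and the boundary estimate that makes the construction Borel.

\section{Results}\label{sec:results}

We apply Theorem~\ref{thm:main} to dimension growth, to group actions, and to local constraints.

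\subsection{Bounded-degree graphs: a growth dichotomy}

\begin{theorem}\label{thm:growth}
Let $G$ be a Borel graph of maximum degree at most $\Delta$, where $\Delta\geq2$.
\begin{enumerate}
\item[(a)] If $G$ has Borel property A, then $d_G(r)=O\bigl((r\log\Delta)^5\bigr)$ for all $r\geq1$, with an absolute implied constant.
\item[(b)] Otherwise, there is $c>0$ such that $d_G(r)\geq e^{cr}$ for all large $r$.
\end{enumerate}
\end{theorem}

Part (a) proves the conjecture of \citep{gmrs}.
It is Theorem~\ref{thm:main} for $H=G^r$, whose degree is at most $\Delta^{2r}$.
The same argument applies to any controlled graph $G$ on a space with Borel property A.
Part (b) is a Borel form of Ozawa's theorem, and Appendix~\ref{app:growth} includes a short proof.
For countable graphs the two parts give the equivalence asked for in \citep[Question 2.13]{ds}.

\subsection{Amenable groups: Schreier graphs}

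\begin{corollary}
Let $\Gamma$ be an amenable group with a finite symmetric generating set $S$.
The Schreier graph $G$ of any Borel action of $\Gamma$, free or not, has Borel property A and satisfies $d_G(r)=O\bigl((r\log(2+|S|))^5\bigr)$.
\end{corollary}

\begin{proof}
Take a finite nonempty $\Phi\subseteq\Gamma$ with $|\Phi a\,\triangle\,\Phi|\leq\varepsilon|\Phi|$ for all $a\in S$.
Let $\mu_v$ be the law of $\gamma v$ for uniform $\gamma\in\Phi$.
These measures have bounded support radius and satisfy $\|\mu_{av}-\mu_v\|_1\leq\varepsilon$.
The triangle inequality gives Borel property A, and Theorem~\ref{thm:growth} applies.
\end{proof}

\subsection{Local constraints: proper colourings and the local lemma}

Let $\chi$ and $\chi_B$ denote the ordinary and Borel chromatic numbers.

\begin{corollary}\label{cor:local}
Let $G$ be a Borel graph with Borel property A and maximum degree at most $\Delta$, where $\Delta\geq2$.
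There is an absolute constant $C'$ for which the following statements hold.
\begin{enumerate}
\item[(a)] $\chi_B(G)\leq C'\chi(G)\log^5\Delta$.
\item[(b)] Let $\Sigma$ be a finite nonempty set. For each vertex $v$, let $\mathcal B_v$ be a set of forbidden $\Sigma$-labellings of the closed neighbourhood of $v$, depending on $v$ in a Borel way. If each $\mathcal B_v$ has uniform probability at most $\exp(-C'\log^6\Delta)$, then some Borel labelling $X\to\Sigma$ avoids all of them.
\end{enumerate}
\end{corollary}

The proof is in Appendix~\ref{app:local}.
Part (a) fails without property A, since there are acyclic $\Delta$-regular Borel graphs with $\chi_B=\Delta+1$ \citep{marks}, and even hyperfinite ones \citep{cjmst-hyp}.
Borel local lemmas were known for graphs of subexponential volume growth \citep{cgmpt} and for graphs of finite asymptotic separation index \citep{bw}.
Part (b) requires a smaller failure probability than those results, but covers the actions of all finitely generated amenable groups.

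\section{Discussion}\label{sec:discussion}

For a Borel graph of bounded degree, Borel property A, subexponential Borel dimension growth and polynomially bounded Borel dimension growth are equivalent.
The underlying colouring theorem has the correct polylogarithmic form.
Indeed, $\Z^n$ with $\ell_\infty$-adjacency has degree $3^n-1$ and needs $n+1$ colours by the Hex theorem \citep{gale}.
We do not claim that the exponent $5$ is optimal; most of the loss comes from the boundary in Lemma~\ref{lem:stable}.
We also leave open whether Corollary~\ref{cor:local}(b) holds under a polynomial condition on the failure probability.
Finally, our colourings at different scales are unrelated to one another, so the argument does not prove that Borel property A implies hyperfiniteness.

\begin{thebibliography}{99}\small

\bibitem{anwz} G.~Arzhantseva, G.~A. Niblo, N.~Wright and J.~Zhang. A characterization for asymptotic dimension growth. arXiv:1612.06638.

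\bibitem{bf} J.~Beck and T.~Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.}, 3, 1981.

\bibitem{bw} A.~Bernshteyn and F.~Weilacher. Borel versions of the Local Lemma and LOCAL algorithms for graphs of finite asymptotic separation index. Preprint, 2023.

\bibitem{broder} A.~Z. Broder. On the resemblance and containment of documents. In \emph{Compression and Complexity of Sequences}, 1997.

\bibitem{cjmst-hyp} C.~Conley, S.~Jackson, A.~Marks, B.~Seward and R.~Tucker-Drob. Hyperfiniteness and Borel combinatorics. \emph{J. Eur. Math. Soc.}, 22, 2020.

\bibitem{cjmst-dim} C.~Conley, S.~Jackson, A.~Marks, B.~Seward and R.~Tucker-Drob. Borel asymptotic dimension and hyperfinite equivalence relations. \emph{Duke Math. J.}, 172, 2023.

\bibitem{cgmpt} E.~Cs\'oka, \L.~Grabowski, A.~M\'ath\'e, O.~Pikhurko and K.~Tyros. Borel version of the Local Lemma. Preprint, 2016.

\bibitem{dran} A.~Dranishnikov. Groups with a polynomial dimension growth. arXiv:math/0405239.

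\bibitem{ds} A.~Dranishnikov and M.~Sapir. On the dimension growth of groups. arXiv:1008.3868.

\bibitem{fg} M.~Fischer and M.~Ghaffari. Sublogarithmic distributed algorithms for Lov\'asz local lemma, and the complexity hierarchy. In \emph{DISC}, 2017.

\bibitem{gale} D.~Gale. The game of Hex and the Brouwer fixed-point theorem. \emph{Amer. Math. Monthly}, 86, 1979.

\bibitem{gmrs} J.~Greb\'ik, A.~S. Marks, V.~Rozho\v{n} and F.~Shinko. Borel dimension growth and hyperfiniteness. arXiv:2608.22565, 2026.

\bibitem{gromov} M.~Gromov. Asymptotic invariants of infinite groups. In \emph{Geometric Group Theory, Vol.~2}. Cambridge University Press, 1993.

\bibitem{kst} A.~S. Kechris, S.~Solecki and S.~Todorcevic. Borel chromatic numbers. \emph{Adv. Math.}, 141, 1999.

\bibitem{ls} H.~B. Lawson and J.~Simons. On stable currents and their application to global problems in real and complex geometry. \emph{Ann. of Math.}, 98, 1973.

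\bibitem{lsv} L.~Lov\'asz, J.~Spencer and K.~Vesztergombi. Discrepancy of set-systems and matrices. \emph{European J. Combin.}, 7, 1986.

\bibitem{lm} S.~Lovett and R.~Meka. Constructive discrepancy minimization by walking on the edges. \emph{SIAM J. Comput.}, 44, 2015.

\bibitem{marks} A.~S. Marks. A determinacy approach to Borel combinatorics. \emph{J. Amer. Math. Soc.}, 29, 2016.

\bibitem{ozawa} N.~Ozawa. Metric spaces with subexponential asymptotic dimension growth. arXiv:1108.3165.

\bibitem{yu} G.~Yu. The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space. \emph{Invent. Math.}, 139, 2000.

\end{thebibliography}

\appendix

\section{Proofs}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:system}}\label{app:system}

\begin{proof}
Let $R$ bound the lengths of the edges of $H$, and let $\Delta$ bound its degree.
Take $\mu_v$ and $R'$ from property A with parameters $R$ and $\varepsilon\leq1/2$.
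Let $n$ bound the size of an $R'$-ball, fix an integer $J\geq n/\varepsilon$, and put
\[
 B_v=\{(w,i)\in X\times[J]: i\leq J\mu_v(w)\}.
\]
Then $|B_v|\geq J-n\geq J/2$, and $|B_u\triangle B_v|\leq J\varepsilon+2n\leq3J\varepsilon$ for $u\sim v$.

Choose a Borel map $c:X\to[k]$, with $k$ finite, that separates distinct points at distance at most $2R'+R$.
For each linear order on $[k]\times[J]$, let $a(v)$ be the element $(w,i)$ of $B_v$ for which $(c(w),i)$ is least, and form the Borel set
\[
 U=\{v:a(u)=a(v)\text{ for all }u\sim v\}.
\]
The map $a$ is constant on each component of $H[U]$, so each component lies in an $R'$-ball.
Thus $U$ is $H$-clustered.
For $u\sim v$, the fraction of orders with $a(u)\neq a(v)$ is $|B_u\triangle B_v|/|B_u\cup B_v|\leq6\varepsilon$.
Taking $\varepsilon\leq\eta/(12\Delta)$ gives an $(M_0,\eta/2)$-system, where $M_0$ is the number of orders.
For any $M\geq2M_0/\eta$, repeat this system $\lfloor M/M_0\rfloor$ times and fill the remaining places with empty sets.
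\end{proof}

\subsection{Proof of Lemma~\ref{lem:stable}}\label{app:stable}

\begin{proof}
Set
\[
 \varepsilon=\delta^2,\qquad K=25p,\qquad \beta=\frac{\varepsilon^2}{384K^2},\qquad \lambda=3\beta^2,\qquad L=K(1+1/\beta).
\]
The quantity $p/(\varepsilon\lambda)$ is a constant multiple of $p^5/\varepsilon^5=\ell^5\delta^{-20}$.
We choose $C_0$ so that the hypothesis on $N$ gives
\begin{equation}\label{eq:N}
 N\geq\frac{200p}{\varepsilon\lambda}.
\end{equation}
In this proof, all arcs considered have an endpoint in $A$, and complements are taken in $A^+$.

\paragraph{The weighted graph.}
For an arc $e=(v,u)$, let $\pi^\pm_{e,t}$ be the corresponding exponential in the definition of $O_{v,t}$, divided by the whole argument of the logarithm.
Put
\[
 \pi_{e,t}=\pi^+_{e,t}+\pi^-_{e,t},\qquad \pi_e=\frac1N\sum_t\pi_{e,t}=\frac{\partial F_v}{\partial z_e}>0,\qquad \sigma_e=-\frac{\partial F_u}{\partial z_e}>0.
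\]
For each $t$, the sum of $\pi_{e,t}$ over arcs with a given tail is at most one.
The sum of $\sigma_e$ over arcs with a given head is at most one.
Condition (i) says that
\[
 m_e:=\alpha_v\pi_e=\alpha_u\sigma_e.
\]
Hence the arcs leaving any vertex $v$ have total weight at most $\alpha_v$, and so do the arcs entering it.
Write $m(S\to T)$ for the total weight of arcs from $S$ to $T$, and write $\nabla\phi(e)=\phi(u)-\phi(v)$.

\paragraph{Choosing a domain.}
For $D\subseteq A$ and $u\in D$, define $c_u(D)=\min\{\alpha_u,\,m(D^c\to u)/\beta\}$ and
\[
 \Psi(D)=\sum_{u\in D}\alpha_u(\bar g_u+\varepsilon)+K\,m(D\to D^c)+K\sum_{u\in D}c_u(D).
\]
Both $m(A\to\partial A)$ and $m(\partial A\to A)$ are at most $\sum_{v\in\partial A}\alpha_v$.
The lemma therefore follows if $\Psi(A)\geq0$.

Suppose that $\Psi(A)<0$, and let $D$ minimise $\Psi$.
Removing vertices with $\alpha_u=0$ does not change $\Psi$, so we may assume that $\alpha>0$ on $D$.
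The set $D$ is nonempty because $\Psi(\emptyset)=0$.
For $u\in D$ and $\phi\in\R^D$, put $b_u=m(u\to D^c)+c_u(D)$ and
\[
 \|\phi\|^2=\sum_{u\in D}\alpha_u\phi(u)^2,\qquad
 \cE(\phi)=\sum_{e\subseteq D}m_e\nabla\phi(e)^2,\qquad
 b(\phi)=\sum_{u\in D}b_u\phi(u)^2.
\]
Here $e\subseteq D$ means that both endpoints are in $D$.
For $S\subseteq D$, the inequality $\Psi(D\setminus S)\geq\Psi(D)$ gives
\begin{equation}\label{eq:subset}
 \sum_{u\in S}\bigl(\alpha_u(\bar g_u+\varepsilon)+Kb_u\bigr)
 \leq K\,m(D\setminus S\to S)+K\sum_{u\in D\setminus S}\min\Bigl\{\alpha_u,\frac{m(S\to u)}\beta\Bigr\}.
\end{equation}
Apply this to $S=\{u:\phi(u)^2>y\}$ and integrate over $y>0$.
Let $\kappa=\varepsilon/(8K)\leq1$, and recall that $a_1^2\leq(1+\kappa)a_2^2+(2/\kappa)(a_1-a_2)^2$.
The integral of $m(D\setminus S\to S)$ is
\[
 \sum_{(v,u)\subseteq D}m_{vu}\bigl(\phi(u)^2-\phi(v)^2\bigr)_+\leq\kappa\|\phi\|^2+\frac2\kappa\cE(\phi).
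\]
In the last sum of \eqref{eq:subset}, the vertex $u$ appears only when $y\geq\phi(u)^2$.
Bound its term by $\alpha_u$ for $y\leq(1+\kappa)\phi(u)^2$, and by $m(S\to u)/\beta$ for larger $y$.
The integral of that sum is then at most
\[
 \kappa\|\phi\|^2+\frac1\beta\sum_{(v,u)\subseteq D}m_{vu}\bigl(\phi(v)^2-(1+\kappa)\phi(u)^2\bigr)_+
 \leq\kappa\|\phi\|^2+\frac2{\kappa\beta}\cE(\phi).
\]
Since $2K\kappa=\varepsilon/4$ and $4K/(\kappa\beta)=\varepsilon/(4\lambda)$, we obtain
\begin{equation}\label{eq:coarea}
 \sum_{u\in D}\alpha_u(\bar g_u+\varepsilon)\phi(u)^2+Kb(\phi)\leq\frac\varepsilon4\|\phi\|^2+\frac\varepsilon{4\lambda}\cE(\phi).
\end{equation}

\paragraph{Small eigenvalues.}
Let $\cL$ be the operator on $\R^D$ given by
\[
 \alpha_v(\cL\psi)(v)=\sum_{u\in D,\ u\sim v}(m_{vu}+m_{uv})(\psi(v)-\psi(u)).
\]
It is self-adjoint for $\|\cdot\|$, and its quadratic form is $\cE$.
Let $\cV$ be the span of its eigenfunctions with eigenvalue at most $\lambda$, and let $\phi_1,\dots,\phi_k$ be an orthonormal basis of $\cV$.
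The constants lie in $\cV$, so $k\geq1$.
Put $\bar b=\sum_ib(\phi_i)$.

We will move $x$ only on
\[
 D'=\{u\in D:m(D^c\to u)\leq\beta\alpha_u\}.
\]
For $\phi\in\R^D$, let $\tilde\phi$ equal $\phi$ on $D'$ and zero elsewhere.
On $D\setminus D'$ we have $b_u\geq\alpha_u$.
Using $|\bar g_u|\leq p$ and \eqref{eq:coarea}, we get
\begin{equation}\label{eq:gain}
 \sum_{i=1}^k\sum_{u\in D}\alpha_u\bar g_u\tilde\phi_i(u)^2\leq-\frac{\varepsilon k}2-(K-p)\bar b.
\end{equation}
Moreover, $\sum_em_e\nabla\tilde\phi(e)^2\leq2\cE(\phi)+4b(\phi)$.
Indeed, the arcs between a vertex $u\in D'$ and $D^c$ contribute at most $b_u\phi(u)^2$.
On an arc between $v\in D'$ and $u\in D\setminus D'$, use $\phi(v)^2\leq2\nabla\phi(e)^2+2\phi(u)^2$, noting that the arcs at $u$ have total weight at most $2\alpha_u\leq2b_u$.
Arcs within $D'$ keep their contribution to $\cE(\phi)$, and all other arcs contribute zero.
Consequently,
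\begin{equation}\label{eq:energy}
 \Theta:=\sum_{i=1}^k\sum_em_e\nabla\tilde\phi_i(e)^2\leq2\lambda k+4\bar b.
\end{equation}

\paragraph{Cancelling the first variation.}
For $\xi=(\xi_1,\dots,\xi_N)\in\cV^N$, consider the direction $\dot x_t=\tilde\xi_t$.
Define
\[
 \gamma_e=\frac1{N\pi_e}\sum_t(\pi^+_{e,t}-\pi^-_{e,t})\nabla\tilde\xi_t(e).
\]
Set $\dot z_e=-\gamma_e$ on arcs from $D^c$ to $D$, and $\dot z_e=0$ on arcs with head outside $D$.
On arcs within $D$, set $\dot z_e=\nabla\psi(e)$, where $\psi\in\R^D$ will be chosen below.
This direction is $A$-movable, and the first derivative of $F_v$ along it is
\[
 \dot F_v=\frac1N\sum_tg'_{v,t}\tilde\xi_t(v)+\sum_{e=(v,\cdot)}\pi_e(\gamma_e+\dot z_e)-\sum_{e=(\cdot,v)}\sigma_e\dot z_e.
\]
Derivatives of $g_{v,t}$ are evaluated at $(s_v,x_t(v))$.
For $v\notin D$, every term vanishes.
For $v\in D$, the identity defining $m_e$ gives $\dot F_v=\omega(v)-(\cL\psi)(v)$, where $\omega=\omega_1+\omega_2+\omega_3$ and
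\[
 \omega_1(v)=\frac1N\sum_tg'_{v,t}\tilde\xi_t(v),\qquad
 \omega_2(v)=\sum_{e=(v,\cdot)}\pi_e\gamma_e,\qquad
 \omega_3(v)=\frac1{\alpha_v}\sum_{e:\,D^c\to v}m_e\gamma_e.
\]
The map $\xi\mapsto\omega$ is linear, so $W=\{\xi\in\cV^N:\omega\perp\cV\}$ has codimension at most $k$.
For $\xi\in W$, choose $\psi\perp\cV$ with $\cL\psi=\omega$.
Then $\dot F_v=0$ for all $v$, and
\begin{equation}\label{eq:flow}
 \sum_{e\subseteq D}m_e\dot z_e^2=\cE(\psi)\leq\|\omega\|^2/\lambda.
\end{equation}

\paragraph{The second variation.}
Define two quadratic forms on $\cV^N$ by
\[
 Q_0(\xi)=\frac1N\sum_t\sum_{v\in D}\alpha_vg''_{v,t}\tilde\xi_t(v)^2,\qquad
 Q_1(\xi)=\frac1N\sum_t\sum_{e=(v,u)}\alpha_v\pi_{e,t}\nabla\tilde\xi_t(e)^2.
\]
If the $a_j$ are affine functions, the second derivative of $p^{-1}\log(1+\sum_je^{pa_j})$ is at most $p\sum_jw_j\dot a_j^2$, where $w_j=e^{pa_j}/(1+\sum_ie^{pa_i})$.
Applying this to $O_{v,t}$ and $P_v$ gives
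\[
 \ddot\Lambda\leq Q_0(\xi)+2pQ_1(\xi)+3p\sum_em_e\dot z_e^2.
\]
Jensen's inequality gives $\sum_em_e\gamma_e^2\leq Q_1(\xi)$.
By condition (ii) and \eqref{eq:flow}, the quadratic form
\[
 Q=Q_0+5pQ_1+\frac{3p}\lambda\|\omega\|^2
\]
is therefore nonnegative on $W$.

Give $\cV^N$ the squared norm $\sum_t\|\xi_t\|^2$.
The form $Q-Q_0$ is positive semidefinite, and $Q_0$ has operator norm at most $p/N$.
Since $\dim W^\perp\leq k$, it follows that
\begin{equation}\label{eq:lower}
 \tr Q\geq-kp/N.
\end{equation}

\paragraph{Evaluating the trace.}
The trace of a quadratic form is its expectation at a standard Gaussian vector.
Let $\xi_1,\dots,\xi_N$ be independent standard Gaussian vectors in $\cV$.
Then $\tr Q_0$ is the left side of \eqref{eq:gain}, and $\tr Q_1=\Theta$.
Independence and $|g'_{v,t}|\leq1$ give $\E\|\omega_1\|^2\leq k/N$.
Independence, Cauchy--Schwarz and $\sum_{e=(v,\cdot)}\pi_{e,t}\leq1$ give
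\[
 \E\omega_2(v)^2\leq\frac1{N^2}\sum_t\sum_{e=(v,\cdot)}\pi_{e,t}\sum_i\nabla\tilde\phi_i(e)^2,
\]
so $\E\|\omega_2\|^2\leq\Theta/N$.
The function $\omega_3$ vanishes outside $D'$.
For $v\in D'$ and an arc $e$ from $D^c$ to $v$, Jensen's inequality gives $\E\gamma_e^2\leq\sum_i\phi_i(v)^2$.
Hence
\[
 \alpha_v\E\omega_3(v)^2\leq\frac{m(D^c\to v)^2}{\alpha_v}\sum_i\phi_i(v)^2\leq\beta^2c_v(D)\sum_i\phi_i(v)^2,
\]
and $\E\|\omega_3\|^2\leq\beta^2\bar b$.
Combining these bounds with \eqref{eq:gain}, \eqref{eq:energy} and $\lambda=3\beta^2\leq1$ yields
\begin{align*}
 \tr Q+\frac{kp}N
 &\leq-\frac{\varepsilon k}2-24p\bar b+\frac{kp}N+5p\Theta+\frac{9p}\lambda\Bigl(\frac{k+\Theta}N+\beta^2\bar b\Bigr)\\
 &\leq k\Bigl(-\frac\varepsilon2+10p\lambda+\frac{28p}{\lambda N}\Bigr)+p\bar b\Bigl(-1+\frac{36}{\lambda N}\Bigr).
\end{align*}
We have $10p\lambda\leq\varepsilon/100$.
By \eqref{eq:N}, $28p/(\lambda N)\leq0.14\,\varepsilon$ and $\lambda N\geq200$.
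Both brackets are negative and $k\geq1$, which contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:advance}}\label{app:advance}

\begin{proof}
Let $y$ denote the vector of $A$-movable variables and $y^0$ its initial value.
For $0\leq r\leq\tau$, put
\[
 E_v(r,y)=
 \begin{cases}
 F_v(s_v+r;y)-F_v(s_v;y^0)-\delta^2r,&v\in A,\\
 F_v(s_v;y)-F_v(s_v;y^0)-Lr,&v\in\partial A,
 \end{cases}
\]
and define
\[
 J(r,y)=\sum_{v\in A^+}E_v(r,y)_+^3,\qquad V(r)=\inf_yJ(r,y).
\]

We first check that the infimum is attained.
All terms in each $F_v$ are nonnegative.
An upper bound on $J$ therefore bounds each movable $z_{vu}$ from below, through $P_u$, and bounds $z_{vu}+|x_t(u)-x_t(v)|$ from above, through $O_{v,t}$.
Thus the movable $z$ and the differences of $x$ across arcs meeting $A$ are bounded.
On a component of $H[A]$ with a neighbour outside $A$, this bounds $x$ itself.
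Any other component of $H[A]$ is a whole component of $H$, and on it we may shift each $x_t$ by a multiple of $2\pi$ without changing $J$.
Since $J(r,y^0)$ is bounded in $r$, a single compact set contains a minimiser for every $r$.
In particular, $V$ is continuous.

Fix $r<\tau$ and a minimiser $y$, and set $\alpha_v=3E_v(r,y)_+^2$.
The function $J$ is twice continuously differentiable in $y$.
Its gradient is $\sum_v\alpha_v\nabla_yF_v$, and its second derivative along a direction is
\[
 \sum_v\alpha_v\ddot F_v+6\sum_v(E_v)_+\dot F_v^{\,2}.
\]
So the hypotheses of Lemma~\ref{lem:stable} hold at $y$, with times $s_v+r$ on $A$ and $s_v$ on $\partial A$.
By that lemma and \eqref{eq:heat},
\[
 \partial_rJ(r,y)=\sum_{v\in A}\alpha_v\bigl(-\tfrac12\bar g_v-\delta^2\bigr)-L\sum_{v\in\partial A}\alpha_v\leq0.
\]
As $V(r')\leq J(r',y)$ with equality at $r'=r$, the upper right Dini derivative of $V$ is nonpositive at every $r<\tau$.
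A continuous function with this property is nonincreasing.
Hence $V(\tau)=V(0)=0$, and a minimiser at $\tau$ is the required state.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sample}}\label{app:sample}

\begin{proof}
Let $q=\delta^2/(L+p)$.
The graph $H^2$ is controlled, so Lemma~\ref{lem:system} supplies the $(M,q)$-system for Algorithm~\ref{alg:sample}.
Distinct components $A$ of $H^2[A_j]$ have disjoint sets $A^+$.
Their updates thus change disjoint sets of variables and affect disjoint sets of functions $F_v$.
They can be performed simultaneously.

To make the updates Borel, we maintain the invariant that $x$, $z$ and $s$ are Borel and take finitely many values.
It holds initially.
In a given round, the problem for a component $A$ is determined by the ordered graph on the vertices within $H$-distance two of $A$, labelled by membership in $A$, the state, the times and the functions $h_{v,t}$.
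The components have bounded size, so only finitely many isomorphism types occur, and the type is a Borel function of a vertex of $A$.
Fix one solution from Lemma~\ref{lem:advance} for each type.
Using these solutions preserves the invariant.

Write $\bar h_v=N^{-1}\sum_t\E h_{v,t}(Z)$.
Initially $O_{v,t}$ and $P_v$ are at most $\ell/p=\delta^2$, so $F_v\leq\delta\bar h_v+2\delta^2$.
The rounds with $v\in A_j$ increase $F_v(s_v;x,z)$ by at most $\delta^2$ in total.
There are at most $qM$ other rounds, and they increase it by at most $Lq$.
At the end $s_v\geq1-q$, so by \eqref{eq:heat} replacing $s_v$ by $1$ costs at most $pq$.
The final state therefore satisfies
\begin{equation}\label{eq:final}
 F_v(1;x,z)\leq\delta(\bar h_v+4\delta)\leq2\delta\qquad\text{for all }v\in X.
\end{equation}
For every arc, $-z_{vu}\leq P_u\leq2\delta$.
If $|x_t(u)-x_t(v)|>3\delta$ for some $u\sim v$, then
\[
 O_{v,t}\geq z_{vu}+|x_t(u)-x_t(v)|>\delta.
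\]
Since $g_{v,t}(1,\cdot)=\delta h_{v,t}$, the left side of \eqref{eq:sample} is at most $F_v(1;x,z)/\delta$.
Now apply \eqref{eq:final}.
\end{proof}

\subsection{Proofs of Lemma~\ref{lem:halve} and Theorem~\ref{thm:main}}\label{app:main}

\begin{proof}[Proof of Lemma~\ref{lem:halve}]
Write the given system as $(U_t^+,U_t^-)_{t\in[N]}$.
Choose a smooth $2\pi$-periodic function $f:\R\to[0,1]$ that equals $1$ on $[6\delta,\pi-6\delta]$, vanishes outside $(3\delta,\pi-3\delta)+2\pi\Z$, and satisfies $|f'|\leq\delta^{-1}$ and $|f''|\leq\delta^{-2}$.
Put
\[
 h_{v,t}(y)=1-\one\{v\in U_t^+\}f(y)-\one\{v\in U_t^-\}f(-y).
\]
The functions $f(y)$ and $f(-y)$ have disjoint supports, so Theorem~\ref{thm:sample} applies.
Let $x$ be the resulting map.

The density of $Z$ modulo $\pi$ is at most $(2\pi)^{-1/2}+\pi^{-1}<3/4$, by unimodality.
Thus $Z$ is within $6\delta$ of $\pi\Z$ with probability at most $9\delta$, and $\E f(Z)=\E f(-Z)\geq(1-9\delta)/2$.
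It follows that
\[
 \frac1N\sum_t\E h_{v,t}(Z)\leq\frac1{2N}\sum_t\sum_\pm\one\{v\notin U_t^\pm\}+9\delta\leq\eta+9\delta.
\]

Let $U_t$ consist of the vertices $v$ for which, for one choice of sign, $v\in U_t^\pm$ and $\pm\sin x_t(u)>0$ for $u=v$ and all $u\sim v$.
Adjacent vertices of $U_t$ use the same sign.
Each component of $H[U_t]$ is therefore contained in a component of $H[U_t^+]$ or of $H[U_t^-]$, so $U_t$ is $H$-clustered.
If $h_{v,t}(x_t(v))<1$ and $|x_t(u)-x_t(v)|\leq3\delta$ for all $u\sim v$, then $v\in U_t$.
By \eqref{eq:sample}, each vertex is missing from at most $(\eta+13\delta)N$ of the sets $U_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N=\lceil C_1\eta^{-20}\ell^5\rceil$ and $\delta_j=(C_0\ell^5/(2^jN))^{1/20}$ for $j\geq0$.
For a large absolute constant $C_1$, we have $13\sum_{j\geq0}\delta_j\leq\eta/2$, and in particular $\delta_j\leq1/4$.
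Lemma~\ref{lem:system} gives a $(2^nN,\eta/2)$-system for some $n\geq1$.
Apply Lemma~\ref{lem:halve} with parameters $\delta_{n-1},\dots,\delta_0$ in turn.
The result is an $(N,\eta)$-system.
For the last assertion, take $\eta=1/2$ and colour each vertex by the first set that contains it.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:growth}(b)}\label{app:growth}

\begin{proof}
We show that $\liminf_{r\to\infty}r^{-1}\log d_G(r)=0$ implies Borel property A.
Let $\rho$ be the path metric of $G$, fix $r$, and put $n=d_G(r)$.
Partition $X$ into $n$ sets that are $G^r$-clustered, and call their $G^r$-components \emph{pieces}.
Let $a=2\log(2n)/r$.
For each piece $Y$, define
\[
 f_v(Y)=\Bigl(e^{-a\rho(v,Y)}-\frac1{2n}\Bigr)_+.
\]
This vanishes unless $\rho(v,Y)<r/2$, so $f_v$ has at most $n$ nonzero entries.
The piece containing $v$ gives $\|f_v\|_1\geq1/2$.
For adjacent $u,v$,
\[
 |f_u(Y)-f_v(Y)|\leq(e^a-1)\Bigl(f_v(Y)+\frac1{2n}\Bigr).
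\]
Summing over the at most $2n$ relevant pieces gives $\|f_u-f_v\|_1\leq3(e^a-1)\|f_v\|_1$.
Let $\mu_v$ place mass $f_v(Y)/\|f_v\|_1$ on the least point of $Y$.
These measures are Borel, have uniformly bounded support radius, and differ by at most $6(e^a-1)$ across an edge.
By assumption, $a$ can be made arbitrarily small.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:local}}\label{app:local}

\begin{proof}
For (a), apply Theorem~\ref{thm:main} to $G$.
On each monochromatic component, choose the lexicographically first proper colouring with $\chi(G)$ colours.
The pair formed by the two colours of a vertex is a Borel proper colouring of $G$.

For (b), we use the conditioning argument of Fischer and Ghaffari \citep{fg}, which was brought to the Borel setting in \citep{bw}.
Recall the Lov\'asz local lemma: finitely many events determined by independent variables can be avoided simultaneously if each shares variables with at most $d$ others and has probability at most $1/(e(d+1))$.

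Apply Theorem~\ref{thm:main} to $G^2$, obtaining $n=O(\log^5\Delta)$ colours.
Put $T=e(\Delta^2+1)$ and $p_0=\exp(-C'\log^6\Delta)$.
We label the colour classes in order.
After $j$ classes, we require each $\mathcal B_v$ to have conditional probability at most $p_0T^j$ when the remaining labels are independent and uniform.

Suppose that this holds after $j$ classes, and let $Y$ be a $G^2$-component of the next class.
Each closed neighbourhood meets at most one such component.
Label $Y$ uniformly at random.
For each $v$ whose closed neighbourhood meets $Y$, Markov's inequality shows that the new conditional probability of $\mathcal B_v$ exceeds $p_0T^{j+1}$ with probability at most $1/T$.
These events are finite in number, and each shares variables with at most $\Delta^2$ others.
The local lemma gives a labelling of $Y$ that avoids them.
Choosing the lexicographically first such labelling on each component is Borel and preserves the requirement.

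For large $C'$ we have $p_0T^n<1$.
Once all vertices are labelled, each conditional probability is $0$ or $1$, and so it is $0$.
\end{proof}

\end{document}
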